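\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\C}{\mathbb C}
\newcommand{\hP}{\widehat\Pi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\baselineskip=16pt

\title[Operators with compact imaginary part]
  {An operator with compact imaginary part\\
   need not have an invariant subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We construct a compact perturbation of a self-adjoint operator on a
  complex Hilbert space which has no non-trivial closed invariant
  subspace. Thus the theorems of Lomonosov and Simoni\v c on real
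  invariant subspaces have no complex analogue. The singular numbers of
  the perturbation can be kept below any positive non-increasing sequence
  $(\sigma_k)$ with $\sum\sigma_k/k=\infty$, so that Macaev's invariant
  subspace theorem is sharp. We also determine which essentially normal
  operators have a compact perturbation without invariant subspaces.
\end{abstract}

\maketitle

Hilbert spaces are complex and separable unless stated otherwise, and
inner products are linear in the first variable. By an invariant subspace
of a bounded operator we mean a closed one, different from $\{0\}$ and
from the whole space. The singular numbers of a compact operator $K$ are
written $s_1(K)\ge s_2(K)\ge\dots$.

How much compactness forces an operator to have an invariant subspace?
Compact operators have one by N.~Aronszajn and K.~T.~Smith~\cite{AS}, and
V.~Lomonosov~\cite{L1} extended this to every operator commuting with a
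non-scalar operator which commutes with a non-zero compact operator.
V.~G.~Troitsky~\cite{Tr} found the limit of this line of generalization: by
means of an operator of C.~J.~Read~\cite{R} he showed that one more link
in the chain is too many. We are concerned with the other classical line,
in which the compact operator is the imaginary part $\Im T=(T-T^*)/2i$.
In 1961 V.~I.~Macaev~\cite{M} proved that $T$ has an invariant subspace if
\[
  \sum_{k=1}^\infty\frac{s_k(\Im T)}{k}<\infty .
\]
Using his extension of Burnside's theorem~\cite{L2}, Lomonosov~\cite{L3}
showed that compactness of $\Im T$ alone yields an invariant
\emph{real}-linear subspace. A.~Simoni\v c~\cite{S} proved that on an
infinite dimensional real Hilbert space every operator with $T-T^*$ compact
has an invariant subspace, and Lomonosov and V.~S.~Shulman~\cite{LS} did
the same for commuting families. The original question, whether every
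compact perturbation of a self-adjoint operator on a complex Hilbert space
has an invariant subspace, was left open.

The general Invariant Subspace Problem, settled for Banach spaces by
P.~Enflo~\cite{E} and by Read, has recently received a negative solution
on Hilbert space~\cite{C}; see \cite{Ba,Ta} for accounts of it, and
\cite{KL} for contractions of spectral radius one. That construction does
not answer the question above. It produces norm limits of infinite
ampliations of matrices, and the $C^*$-algebra generated by such a limit
contains no non-zero compact operator; see \cite[Theorem~A]{Ba}.

We show that the answer is negative, and that Macaev's condition marks the
exact boundary: \emph{for every positive non-increasing sequence
$(\sigma_k)$ with $\sum\sigma_k/k=\infty$ there is an operator $T$ without
invariant subspaces such that $\Im T$ is compact and
$s_k(\Im T)\le\sigma_k$ for all $k$} (Theorem~\ref{t:sa}). The same
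construction shows that \emph{a normal operator has a compact perturbation
without invariant subspaces if and only if its essential spectrum is
connected and contains more than one point} (Theorem~\ref{t:normal}).

Section~\ref{s:lemmas} contains three preliminary lemmas. In
Section~\ref{s:ext} we describe several ways to enlarge a matrix, and in
Section~\ref{s:op} we combine them to define $T$. The absence of invariant
subspaces is proved in Section~\ref{s:proof}, and the two theorems are
deduced in Section~\ref{s:cons}.

As in Read's work, the operator is built on an increasing sequence of
finite dimensional spaces, each carrying a second system of coordinates in
which the operator is simple. As in \cite{C,Ba,Ta}, we test a pair of
vectors against polynomials, and we join nilpotent blocks into a single
Jordan cell by a small perturbation. No result of those papers is used.

\section{Polynomials and nilpotent matrices}
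\label{s:lemmas}

Until the end of Section~\ref{s:proof} we fix a compact connected set
$\Sigma\subset\C$ with more than one point. Let $\Gamma\subset\Sigma$ be
the boundary of the unbounded component of $\C\setminus\Sigma$, and assume
that $0\in\Gamma$. The main case is $\Sigma=\Gamma=[-1,1]$. In this case we
call a sequence $(\sigma_k)_{k\ge1}$ \emph{admissible} if it is positive
and non-increasing and $\sum\sigma_k/k=\infty$. For any other $\Sigma$
only the positive constant sequences are called admissible.

If $(\sigma_k)$ is admissible, then so is $(\delta\sigma_{pk})_k$ for every
$\delta>0$ and $p\in\mathbb N$. Note also that
\begin{equation}\label{e:sum}
  s_k(A_1\oplus\dots\oplus A_p)\le\max_i s_{\lceil k/p\rceil}(A_i).
\end{equation}
Hence the bounds $s_k(A_i)\le\sigma_{pk}$ for the summands give the bound
$\sigma_k$ for the direct sum.

\begin{lemma}\label{l:interp}
  The set $\Gamma$ has no isolated points. Every function $\varphi$ from a
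  finite subset of $\Gamma$ to the closed unit disc is the restriction of
  a polynomial $p$ with $\abs p\le2$ on $\Sigma$.
\end{lemma}

\begin{proof}
  A punctured disc centred at a point of $\Gamma$ and disjoint from
  $\Gamma$ would lie in the unbounded component of $\C\setminus\Sigma$,
  and its centre would be isolated in $\Sigma$. This proves the first claim.

  For $\lambda$ in the domain of $\varphi$ choose positive continuous
  functions $g_\lambda$ on $\Gamma$ such that $\sum g_\lambda\le5/4$,
  $g_\lambda(\lambda)=1$, and $g_\lambda$ is small at the other points of
  the domain. By the Walsh--Lebesgue theorem \cite[Chapter~II]{G} the real
  parts of polynomials are dense in the real space $C(\Gamma)$; for an
  interval this is the Weierstrass theorem. Approximate $\log g_\lambda$ by
  $\Re p_\lambda$, where $\Im p_\lambda(\lambda)=0$. The entire function
  $\sum\varphi(\lambda)e^{p_\lambda}$ is then bounded by $3/2$ on $\Gamma$,
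  hence on $\Sigma$, and it is as close to $\varphi$ on its domain as we
  wish. Pass to a Taylor polynomial and add a small Lagrange polynomial.
\end{proof}

The next lemma is a form of two classical facts: triangular truncation is
unbounded beyond Macaev's ideal~\cite{GK}, and normal operators with
connected spectrum containing $0$ are limits of nilpotents~\cite{H}.

\begin{lemma}\label{l:nil}
  Let $(\sigma_k)$ be admissible, and let $\Lambda$ be a normal operator
  with spectrum in $\Sigma$ on a finite dimensional Hilbert space $V$. There
  are a finite dimensional Hilbert space $F\supset V$, a normal operator
  $D=\Lambda\oplus\Lambda'$ on $F$ whose spectrum is a $\sigma_1$-net in
  $\Sigma$, and a nilpotent operator $Z$ on $F$ with
  $s_k(Z-D)\le\sigma_k$ for all $k$.
\end{lemma}

\begin{proof}
  Enlarge $\Lambda$ so that its spectrum is a $\sigma_1$-net. By
  \eqref{e:sum} it suffices to treat one eigenvalue at a time. So, given
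  $\lambda\in\Sigma$, we look for a nilpotent $Z$ and a normal $D$ with
  spectrum in $\Sigma$, having $\lambda$ as an eigenvalue, such that
  $s_k(Z-D)\le\sigma_k$.

  Let $m$ be even and $\theta_l=(2l-1)\pi/m$. Consider the strictly lower
  triangular $m\times m$ matrix $Y$ with the entries
  \[
    Y_{ab}=\frac4m\sum_{l=1}^{m/2}\sigma_{2l}\sin\bigl((a-b)\theta_l\bigr),
    \qquad a>b .
  \]
  The $m$ orthogonal vectors $(e^{\pm ia\theta_l})_a$ are eigenvectors of
  $\Im Y$ with the eigenvalues $\mp\sigma_{2l}$, so that
  $s_k(\Im Y)\le\sigma_k$. Since $\sin((m-a)\theta_l)=\sin(a\theta_l)$, the
  matrix $\Re Y$ is a circulant. Its row sum
  \[
    \frac2m\sum_{l=1}^{m/2}\sigma_{2l}\cot\frac{\theta_l}2
  \]
  tends to infinity with $m$, because the terms are positive and the $l$-th
  of them tends to $4\sigma_{2l}/((2l-1)\pi)$. Take $m$ with
  $\norm{\Re Y}\ge1$, and divide $Y$ by an eigenvalue of $\Re Y$ of the
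  largest modulus. We get a nilpotent $Y_0$ such that
  $s_k(\Im Y_0)\le\sigma_k$, $\norm{\Re Y_0}=1$, and $1$ is an eigenvalue of
  $\Re Y_0$. If $\Sigma=[-1,1]$, take $Z=\lambda Y_0$ and
  $D=\lambda\Re Y_0$.

  For any other $\Sigma$ we only need $\norm{Z-D}\le\sigma_1$. The open
  $\sigma_1/2$-neighbourhood of $\Sigma$ is path connected, so some
  polynomial $f$ with $f(0)=0$ and $f(1)=\lambda$ maps $[-1,1]$ into it.
  The argument above, applied to a small constant sequence, gives $Y_0$ with
  $\norm{f(Y_0)-f(\Re Y_0)}\le\sigma_1/2$. Put $Z=f(Y_0)$, and obtain $D$
  from $f(\Re Y_0)$ by moving each eigenvalue to a nearest point of $\Sigma$.
\end{proof}

\begin{lemma}\label{l:nest}
  Let $Z_0$ be the direct sum of nilpotent operators on non-zero finite
  dimensional Hilbert spaces $F_1,\dots,F_N$, and let $M,\gamma>0$.
  Arbitrarily close to $Z_0$ there is an operator $Z$ whose eigenvalues are
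  simple, lie in $\Gamma$, and avoid a given finite set, and whose spectral
  idempotents $E_\lambda$ have the following property. If
  $\norm u,\norm v\le M$ and $\abs{\ip{E_\lambda u}{v}}\le1$ for all
  $\lambda$, then for some $a\in\{1,\dots,N\}$ both the component of $u$ in
  $\bigoplus_{t<a}F_t$ and the component of $v$ in $\bigoplus_{t>a}F_t$ have
  norm at most $\gamma$.
\end{lemma}

\begin{proof}
  Choose an orthonormal basis $f_1,\dots,f_d$ which runs through
  $F_1,\dots,F_N$ in this order and in which $Z_0$ is strictly lower
  triangular. By a small perturbation make all entries just below the
  diagonal non-zero, and call the result $Z_1$. Let $Z$ be $Z_1$ plus a
  diagonal matrix with distinct entries from $\Gamma$, outside the given
  finite set. By Lemma~\ref{l:interp} these entries may tend to $0$.

  Suppose that the property fails along such a sequence of operators $Z$,
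  and let $(u,v)$ be a limit point of the offending pairs. From
  $Z^j=\sum\lambda^jE_\lambda$ we get $\ip{Z_1^ju}{v}=0$ for all $j\ge1$. If
  $u=0$, put $a=N$. Otherwise let the $i$-th coordinate of $u$ be its first
  non-zero one, and let $f_i\in F_a$. The vectors $Z_1^ju$, $j\ge1$, span
  the same space as $f_{i+1},\dots,f_d$. In either case both components in
  question vanish for $(u,v)$. They are therefore smaller than $\gamma$ for
  nearby pairs, a contradiction.
\end{proof}

\section{Frames and their extensions}
\label{s:ext}

A \emph{frame} is an invertible operator $\Phi\colon H\to V$ between finite
dimensional Hilbert spaces, together with an orthogonal decomposition of $V$
into \emph{cells}. Each cell $c$ is a copy of some $\C^d$ and carries a label
$\lambda_c\in\Gamma$; different cells have different labels. Let $\Lambda$ act
as $\lambda_c$ on $c$. The \emph{operator of the frame} is
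$T=\Phi^{-1}\Lambda\Phi$. For a set $X$ of cells, $\Pi_X$ is the orthogonal
projection onto their sum. A \emph{weight} is an operator on $V$ which is a
non-negative scalar on each cell.

The \emph{coordinates} of a pair $x,y\in H$ are $\xi=\Phi x$ and
$\eta=(\Phi^*)^{-1}y$. For every polynomial $p$ we have
\begin{equation}\label{e:poly}
  \ip{p(T)x}{y}=\sum_cp(\lambda_c)\ip{\xi_c}{\eta_c}.
\end{equation}
Let $f_0,\dots,f_{d-1}$ be the standard basis of $\C^d$. In every dimension
$S$ denotes the truncated shift: $Sf_a=f_{a+1}$ for $a<d-1$, and
$Sf_{d-1}=0$. Put
\[
  r=\sum_c\abs{\ip{\xi_c}{\eta_c}},\qquad
  \Omega(X)=\sum_{c\in X}\abs{\ip{S\xi_c}{\eta_c}} .
\]

An \emph{extension} of the frame is a frame $\Phi'$ on an orthogonal sum
$H\oplus E$, together with a normal operator $D$ on $E$ with spectrum in
$\Sigma$. Throughout this section $x+h$ and $y+g$ are arbitrary vectors in
the unit ball of $H\oplus E$, with $x,y\in H$ and $h,g\in E$. The symbols
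$\xi,\eta,r,\Omega$ refer to the pair $x,y$, and $\xi',\eta',r',\Omega'$
refer to the pair $x+h,y+g$.

In the lemmas below we are given a frame, a tolerance $\varepsilon>0$, and an
admissible sequence $(\sigma_k)$. It is part of each statement that the
extension satisfies
\begin{gather}
  s_k(T'-T\oplus D)\le\sigma_k\quad\text{for all }k, \label{e:small}\\
  \norm\xi\le(1+\varepsilon)\norm{\xi'},\qquad
  \norm\eta\le(1+\varepsilon)\norm{\eta'}. \label{e:mono}
\end{gather}

The first two lemmas share the following calculation. Let $B,C\colon V\to E$
intertwine $\Lambda$ with $D$, and $\Lambda^*$ with $D^*$, and suppose that
$BC^*=0$ and $C^*B=0$. Let $Z$ be an operator on $E$, and let $\Psi$ be an
invertible operator from $E$ onto a sum of new cells, such that
$\Psi Z\Psi^{-1}$ acts on each of them as its label. Keep the old cells and put
\[
  \Phi'=(I\oplus\Psi)\,\Theta\,(\Phi\oplus I),\qquad
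  \Theta=\begin{pmatrix}I&-C^*\\B&I\end{pmatrix},\quad
  \Theta^{-1}=\begin{pmatrix}I&C^*\\-B&I\end{pmatrix}.
\]
Then
\begin{equation}\label{e:coord}
  \xi'=\bigl(\xi-C^*h,\ \Psi(h+B\xi)\bigr),\qquad
  \eta'=\bigl(\eta-B^*g,\ (\Psi^*)^{-1}(g+C\eta)\bigr).
\end{equation}
Since $\Theta$ commutes with $\Lambda\oplus D$, we also have
\begin{equation}\label{e:diff}
  T'-T\oplus D=
  \begin{pmatrix}\Phi^{-1}C^*\\I\end{pmatrix}(Z-D)
  \begin{pmatrix}B\Phi&I\end{pmatrix}.
\end{equation}
Thus \eqref{e:small} holds as soon as $s_k(Z-D)\le\delta\sigma_k$, where
$\delta>0$ depends only on $\Phi$, $\norm B$, and $\norm C$. In particular,
$\Psi$ plays no role in \eqref{e:small}.

\begin{lemma}[Forward and backward tests]\label{l:test}
  Let $B_1,\dots,B_N$ be weights. There are a constant $L\ge1$ and an
  extension which keeps the old cells and adds a set $X$ of new ones, with
  the following properties. The spectrum of $D$ is a $\sigma_1$-net in
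  $\Sigma$. The space $E$ contains $N$ orthogonal copies of $V$, and, if
  $h_t,g_t\in V$ are the components of $h,g$ in the $t$-th copy, then
  \begin{enumerate}
    \item[(a)] on the old cells, $\xi'=\xi$ and $\eta'=\eta-\sum_tB_tg_t$;
    \item[(b)] $L\norm{\Pi_X\xi'}\ge
      \bigl(\sum_t\norm{B_t\xi}^2\bigr)^{1/2}-\norm h$;
    \item[(c)] if $r'\le1$, then there is $a\in\{1,\dots,N\}$ such that
      \[
        \Bigl(\sum_{t<a}\norm{B_t\xi}^2\Bigr)^{1/2}\le\norm h+\varepsilon
        \quad\text{and}\quad
        \sum_{t>a}\norm{B_tg_t}\le\varepsilon .
      \]
  \end{enumerate}
  The same statement holds with $(\xi,\xi',h)$ and $(\eta,\eta',g)$
  interchanged.
\end{lemma}

We call the first extension a \emph{forward test}, the second a
\emph{backward test}, and $a$ a \emph{position} of the pair in the test.

\begin{proof}
  Apply Lemma~\ref{l:nil} $N$ times to get spaces $F_t\supset V$. Let
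  $E=\bigoplus F_t$, and let $D$ and $Z_0$ be the direct sums of the normal
  and of the nilpotent operators. Put $B\xi=(B_t\xi)_t$ and $C=0$; note that
  $\norm B$ depends only on the weights. By \eqref{e:sum} we can arrange
  that $s_k(Z_0-D)\le\delta\sigma_k/2$. Take $Z$ from Lemma~\ref{l:nest} with
  \[
    M=1+\norm B\max(\norm\Phi,\norm{\Phi^{-1}}),\qquad
    \gamma=\varepsilon\Big/\Bigl(1+\sum_t\norm{B_t}\Bigr),
  \]
  with eigenvalues different from the old labels, and so close to $Z_0$ that
  $s_k(Z-D)\le\delta\sigma_k$. This gives \eqref{e:small}. The new cells are
  one-dimensional and are labelled by the eigenvalues of $Z$. Let $\Psi$
  diagonalize $Z$, and multiply it by a scalar so that
  $\norm B\norm\Psi\le\varepsilon$. Then
  $\norm{B^*g}\le\varepsilon\norm{\eta'}$, and \eqref{e:coord} gives
  \eqref{e:mono}, (a), and (b) with $L=\max(1,\norm{\Psi^{-1}})$. On the new
  cell $c$ labelled $\lambda$ we have
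  $\ip{\xi'_c}{\eta'_c}=\ip{E_\lambda(h+B\xi)}{g}$. Hence (c) follows from
  Lemma~\ref{l:nest} with $u=h+B\xi$ and $v=g$.

  For the backward test put $C\eta=(B_t\eta)_t$ and $B=0$, and use $\norm C$
  in the definition of $M$. Apply Lemma~\ref{l:nest} to the spaces
  $F_N,\dots,F_1$, in this order, with $u=h$ and $v=g+C\eta$. Scale $\Psi$ so
  that $\norm C\norm{\Psi^{-1}}\le\varepsilon$, and take
  $L=\max(1,\norm\Psi)$.
\end{proof}

\begin{lemma}[Double test]\label{l:double}
  Let $B_0$ and $C_0$ be weights with $B_0C_0=0$. There are a constant
  $L\ge1$ and an extension which keeps the old cells and adds a set $W$ of
  new ones, such that
  \begin{enumerate}
    \item[(a)] $\xi'=\xi$ on the old cells where $C_0$ vanishes, and
      $\eta'=\eta$ on the old cells where $B_0$ vanishes;
    \item[(b)] if $\Omega'(W)\le1/L$, then
      $\norm{B_0\xi}\le\norm h+\varepsilon$ or
      $\norm{C_0\eta}\le\norm g+\varepsilon$.
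  \end{enumerate}
\end{lemma}

\begin{proof}
  As in the previous proof, take $F=F_1\oplus F_2$ with $F_1,F_2\supset V$,
  a normal operator $D_F$ on $F$, and an operator $Z_F$ given by
  Lemma~\ref{l:nest}, now with $\gamma=\varepsilon$ and
  $M=1+\norm{B_0}\norm\Phi+\norm{C_0}\norm{\Phi^{-1}}$. Put
  \[
    E=F\oplus F,\qquad D=D_F\oplus D_F,\qquad Z=Z_F\oplus Z_F .
  \]
  Let $B$ be $B_0$ followed by the inclusion of $V$ in the subspace $F_1$ of
  the first summand. Let $C$ be $C_0$ followed by the inclusion of $V$ in the
  subspace $F_2$ of the second summand. Then $BC^*=0$ and $C^*B=0$, and
  \eqref{e:small} is arranged as before.

  Let $\Psi_0$ diagonalize $Z_F$, and put
  $\Psi=L^{-1/2}\Psi_0\oplus L^{1/2}\Psi_0$. Each eigenvalue $\lambda$ of
  $Z_F$ labels a cell $\C^2$, in which $f_0$ comes from the first summand and
  $f_1$ from the second. By \eqref{e:coord},
  \[
    \norm{C^*h}\le L^{-1/2}\norm{C_0}\norm{\Psi_0^{-1}}\norm{\xi'},\qquad
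    \norm{B^*g}\le L^{-1/2}\norm{B_0}\norm{\Psi_0}\norm{\eta'} .
  \]
  So \eqref{e:mono} holds for large $L$, and (a) is clear. Let $u\in F$ be the
  first component of $h+B\xi$, and let $v\in F$ be the second component of
  $g+C\eta$. On the new cell $c$ labelled $\lambda$ we have
  $\ip{S\xi'_c}{\eta'_c}=L^{-1}\ip{E_\lambda u}{v}$. If $\Omega'(W)\le1/L$,
  then by Lemma~\ref{l:nest} the $F_1$-component of $u$ or the
  $F_2$-component of $v$ has norm at most $\varepsilon$. This gives (b).
\end{proof}

By \eqref{e:poly}, polynomials in the operator of a frame detect $r$, but not
$\Omega$. The last kind of extension makes the old value of $\Omega$ visible
to polynomials, and at the same time passes it on to the new cells.

\begin{lemma}[Refinement]\label{l:refine}
  Let $W$ be a set of cells. There is an extension in which each cell of $W$
  is replaced by finitely many cells, its \emph{children}, while the other
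  cells and the coordinates on them are unchanged, and which has the
  following properties. If $X\subset W$ and $X'$ is the set of children of
  the cells of $X$, then
  \begin{enumerate}
    \item[(a)] $\norm{\Pi_X\xi}\le\norm{\Pi_{X'}\xi'}$ and
      $\norm{\Pi_X\eta}\le\norm{\Pi_{X'}\eta'}$;
    \item[(b)] $\Omega(X)\le\Omega'(X')+\varepsilon$;
    \item[(c)] $\Omega(X)\le r'+2\norm h\norm g+\varepsilon$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Suppose first that $W$ consists of one cell $c=\C^d$. Put
  $M=\max(\norm\Phi,\norm{\Phi^{-1}})$. We shall choose large integers $p$,
  $m$, and $N>d$, in this order. Let $U$ be the cyclic shift
  $f_a\mapsto f_{a+1}$ on $\C^N$, with indices modulo $N$. Let
  $z=m^{-1/2}(1,\dots,1)\in\C^m$, so that
  $\norm{Sz-z}=\norm{S^*z-z}=m^{-1/2}$. Regard $c$ as a subspace of
  $\C^N\otimes\C^m$ by identifying $f_a$ with $f_a\otimes z$ for $0\le a<d$.
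  Let $E$ be its orthogonal complement, and let $D=\lambda_cI$.

  Define a positive operator $R$ on $\C^N\otimes\C^m$ by
  $R(f_a\otimes f_l)=w(a,l)f_a\otimes f_l$, where
  \[
    w(a,l)=
    \begin{cases}
      2^{-pa}                 &\text{if }0\le a<d,\\
      2^{-pd+(a-d)-(p+1)l}    &\text{if }d\le a<N.
    \end{cases}
  \]
  Take $N$ so large that $w(N-1,l)\ge2^p$ for $0\le l<m$. Then
  $w(d,l)\le2^{-p}$, and for every $a$ modulo $N$
  \[
    w(a+1,l)\le2w(a,l),\qquad w(a+1,l+1)\le2^{-p}w(a,l)\quad(l<m-1).
  \]
  It follows that
  \begin{equation}\label{e:R}
    \norm{R(U\otimes I)R^{-1}}\le2,\qquad
    \norm{R(U\otimes S)R^{-1}}\le2^{-p}.
  \end{equation}
  The operator $R$ leaves $c$ invariant, and hence also $E$. Put
  $\Phi'=\Phi\oplus R^{-1}|_E$. The components of $\xi'$ and $\eta'$ in
  $\C^N\otimes\C^m$ are the orthogonal sums
  \[
    \tilde\xi=\xi_c+R^{-1}h,\qquad\tilde\eta=\eta_c+Rg ,
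  \]
  which gives (a) and \eqref{e:mono}. The children of $c$ are the spaces
  $c_\zeta=u_\zeta\otimes\C^m$, where $\zeta^N=1$ and $u_\zeta$ is a unit
  eigenvector of $U$ with the eigenvalue $\zeta$. If all children had the
  label $\lambda_c$, we would have $T'=T\oplus D$. Once $p,m,N$ are fixed,
  we give them distinct unused labels in $\Gamma$, so close to $\lambda_c$
  that \eqref{e:small} holds.

  Let $A$ be either $U\otimes I$ or $U\otimes S$. Then
  \[
    \ip{A\tilde\xi}{\tilde\eta}=\ip{A\xi_c}{\eta_c}+\ip{RA\xi_c}{g}
    +\ip{h}{R^{-1}A^*\eta_c}+\ip{RAR^{-1}h}{g}.
  \]
  The vector $A\xi_c$ is the sum of $S\xi_c\in c$, a vector of norm at most
  $Mm^{-1/2}$ supported where $a<d$, and a vector of norm at most $M$
  supported where $a=d$. The same is true of $A^*\eta_c$, with $S^*\eta_c$ in
  place of $S\xi_c$ and with $a=N-1$ in place of $a=d$. Since $R$ preserves
  $c$ and $h,g\perp c$, we obtain
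  \begin{align*}
    \abs{\ip{A\xi_c}{\eta_c}-\ip{S\xi_c}{\eta_c}}&\le M^2m^{-1/2},\\
    \abs{\ip{RA\xi_c}{g}}&\le M(m^{-1/2}+2^{-p}),\\
    \abs{\ip{h}{R^{-1}A^*\eta_c}}&\le M(2^{pd}m^{-1/2}+2^{-p}).
  \end{align*}
  Choose $p$, and then $m$, so that these three bounds and $2^{-p}$ add up to
  at most $\varepsilon$. On $c_\zeta$ the operator $U\otimes S$ acts as
  $\zeta S$, and $U\otimes I$ acts as $\zeta$. In view of \eqref{e:R}, the two
  choices of $A$ give
  \begin{align*}
    \abs{\ip{S\xi_c}{\eta_c}}&\le
      \sum_\zeta\abs{\ip{S\xi'_{c_\zeta}}{\eta'_{c_\zeta}}}+\varepsilon,\\
    \abs{\ip{S\xi_c}{\eta_c}}&\le
      \sum_\zeta\abs{\ip{\xi'_{c_\zeta}}{\eta'_{c_\zeta}}}
      +2\norm h\norm g+\varepsilon .
  \end{align*}
  For a general $W$, do this for each of its cells with $\varepsilon$ divided
  by the number of cells, and take the orthogonal sum of the spaces $E$.
  Adding up the last two inequalities and using the Cauchy--Schwarz
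  inequality, we get (b) and (c).
\end{proof}

\section{Construction of the operator}
\label{s:op}

Fix an admissible sequence $(\sigma_k)$. We start with $H_0=V_0=\C$,
$\Phi_0=I$, and a single cell labelled $0$. We then extend the frame
infinitely many times. The extensions are grouped into \emph{rounds}, and
the cells into \emph{classes}. At the beginning of round $j\ge1$ the classes
are numbered $0,\dots,j-1$.

If a set $X$ of cells was added by a forward or backward test with the
constant $L$, we write $\hP_X=L\Pi_X$. Such cells are never refined, so this
is a weight in all later frames. Initially, class $0$ is the set $Y_0$
consisting of the first cell, and $\hP_{Y_0}=\Pi_{Y_0}$.

In round $j$ we put $N=j4^j$ and $i(t)=\lfloor(t-1)/4^j\rfloor$ for
$1\le t\le N$. Let $J_t$ be $2^{-j}$ times the projection onto class $i(t)$, as
this class stands at the beginning of the round. Thus the classes are listed
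from the oldest to the newest, each of them $4^j$ times, and
\begin{equation}\label{e:J}
  \sum_{i(t)=i}J_t^2\ \text{ is the projection onto class }i .
\end{equation}
The round consists of the following steps.
\begin{enumerate}
  \item[1)] Perform $N$ backward tests in succession, each with the single
    weight $\hP_{Y_{j-1}}$. Call the sets of new cells $G_1,\dots,G_N$.
  \item[2)] Perform a forward test with the weights $J_t+\Pi_{G_t}$,
    $1\le t\le N$. Call the set of new cells $X_j$.
  \item[3)] Perform a backward test with the weights $J_t+\hP_{G_t}$,
    $1\le t\le N$. Call the set of new cells $Y_j$.
  \item[4)] Perform a double test with $B_0=\hP_{X_j}$ and $C_0=\hP_{Y_j}$.
    Call the set of new cells $W_j$.
  \item[5)] Refine $W_1\cup\dots\cup W_j$. From now on $W_i$ denotes the set of
    children of the former $W_i$; children inherit the class of their parent.
\end{enumerate}
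At the end of the round the sets $G_1,\dots,G_N$ are added to class $j-1$, and
$X_j\cup Y_j\cup W_j$ becomes class $j$.

It remains to specify the parameters. Number all the extensions consecutively.
Let the $n$-th produce the frame $\Phi_n$ on $H_n=H_{n-1}\oplus E_n$, the
operators $T_n$ and $D_n$, and the constant $L_n$; for a refinement put
$L_n=1$. By Lemma~\ref{l:interp} there is a finite set $\mathcal P_n$ of
polynomials, bounded by $2$ on $\Sigma$, which interpolates every function from
the labels of the $n$-th frame to $\{\pm1,\pm i\}$. Starting with
$\delta_0=1$, choose $0<\delta_n\le\delta_{n-1}$ so that
\begin{equation}\label{e:cont}
  \norm{p(R)-p(R')}\le1/n\qquad(p\in\mathcal P_n)
\end{equation}
whenever the operators $R,R'$ have norm at most
$\sigma_1+\max_{\lambda\in\Sigma}\abs\lambda$ and
$\norm{R-R'}\le\delta_n\sigma_1$. The $n$-th extension is performed with the
admissible sequence $(2^{-n}\delta_{n-1}\sigma_{2^nk})_k$ and the tolerance
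\begin{equation}\label{e:eps}
  \varepsilon_n=\frac{2^{-n}}
  {L_1\cdots L_{n-1}\max\bigl(\norm{\Phi_{n-1}},\norm{\Phi_{n-1}^{-1}}\bigr)} .
\end{equation}
Both depend only on the earlier extensions.

Let $H=H_0\oplus E_1\oplus E_2\oplus\cdots$, let $P_n$ be the orthogonal
projection onto $H_n$, and extend $K_n=T_n-T_{n-1}\oplus D_n$ by zero to $H$.
Define
\[
  D=0\oplus D_1\oplus D_2\oplus\cdots,\qquad K=\sum_{n=1}^\infty K_n,\qquad
  T=D+K .
\]
The operator $D$ is normal. Its spectrum and its essential spectrum are equal
to $\Sigma$, because the forward tests contribute arbitrarily fine nets. The
series for $K$ converges in norm, so $K$ is compact. Since
$\sum_n(\lceil k/2^n\rceil-1)<k$, we have
\[
  s_k(K)\le\sum_ns_{\lceil k/2^n\rceil}(K_n)\le\sum_n2^{-n}\sigma_k=\sigma_k .
\]
Moreover,
\begin{equation}\label{e:tail}
  \norm{T-T_n\oplus D|_{H_n^\perp}}\le\sum_{m>n}\norm{K_m}\le\delta_n\sigma_1 .
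\end{equation}

\section{Absence of invariant subspaces}
\label{s:proof}

Suppose that $T$ has an invariant subspace. Take a unit vector $x$ in it and a
unit vector $y$ orthogonal to it, so that $\ip{p(T)x}{y}=0$ for every
polynomial $p$. In the $n$-th frame we consider the pair $P_nx,P_ny$, and we
follow its coordinates $\xi,\eta$ and the quantities $r,\Omega$ as $n$ grows.

The plan is as follows. Steps 2 and 3 make $\hP_{X_j}\xi$ and
$\hP_{Y_j}\eta$ large, so that the double test forces $\Omega(W_j)$ to
exceed a positive threshold. Refinements almost preserve this lower bound, and
yet they force $\Omega(W_j)$ to tend to zero. This is a contradiction, unless
later tests disturb the coordinates on $W_j$. Step 1 and the order of the
weights $J_t$ serve to exclude such a disturbance.

For a suitable $p\in\mathcal P_n$, formula \eqref{e:poly} gives
$r\le2\abs{\ip{p(T_n)P_nx}{P_ny}}$. Since $\norm{p(D)}\le2$, it follows from
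\eqref{e:cont} and \eqref{e:tail} that in the $n$-th frame
\begin{equation}\label{e:r}
  r\le4\norm{x-P_nx}\norm{y-P_ny}+2/n\longrightarrow0 .
\end{equation}
Further, $P_nx$ and $P_ny$ are eventually non-zero, and
$\prod(1+\varepsilon_n)<\infty$. By \eqref{e:mono} there is $0<\kappa\le1$ such
that in all sufficiently late frames
\begin{equation}\label{e:kappa}
  \norm\xi\ge\kappa,\qquad\norm\eta\ge\kappa,\qquad r\le1 .
\end{equation}
From now on we consider only rounds throughout which \eqref{e:kappa} holds. For
each of them fix positions $a_j$ and $b_j$ of our pair in the tests of steps 2
and 3, respectively.

Let $Q_j$ be the projection onto the sum of the spaces $E_n$ added in round
$j$, and put
\[
  e_j=\norm{Q_jx}+\norm{Q_jy}+2^{-j};\qquad\text{then}\quad\sum_je_j^2<\infty .
\]
In each extension of round $j$ the tolerance $\varepsilon$ is at most $2^{-j}$,
and both $\norm h+\varepsilon$ and $\norm g+\varepsilon$ are at most $e_j$.

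The squares of the weights of step 2 add up to the identity. Hence this step
changes $\eta$ on the old cells by at most $e_j$ in norm. The weights of step 3
dominate those of step 2 and vanish on $X_j$. Therefore
Lemma~\ref{l:test}(a,b) and \eqref{e:kappa} show that just after step 3
\begin{equation}\label{e:fresh}
  \norm{\hP_{X_j}\xi}\ge\kappa-e_j,\qquad
  \norm{\hP_{Y_j}\eta}\ge\kappa-2e_j .
\end{equation}

\begin{lemma}\label{l:balance}
  For all large $j$ we have $b_j\le a_j+1$.
\end{lemma}

\begin{proof}
  Suppose that $a_j<t<b_j$. The coordinates of $\eta$ on $Y_{j-1}$ are not
  changed by steps 4 and 5 of round $j-1$, and backward tests do not change
  $\eta$ on old cells. So \eqref{e:fresh} and Lemma~\ref{l:test}(b) give
  \[
    \norm{\hP_{G_t}\eta}\ge\kappa-2e_{j-1}-e_j
  \]
  after step 1 of round $j$. In step 2 only the $t$-th weight is non-zero on
  $G_t$. Since $t>a_j$, Lemma~\ref{l:test}(c) and \eqref{e:eps} show that this
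  step changes $\hP_{G_t}\eta$ by at most $2^{-j}\le e_j$. Since $t<b_j$,
  Lemma~\ref{l:test}(c) for step 3 shows that the resulting vector has norm at
  most $e_j$. Hence $\kappa\le2e_{j-1}+3e_j$, which fails for large $j$.
\end{proof}

\begin{lemma}\label{l:bounded}
  There is an integer $q_0$ such that, in all sufficiently late rounds,
  $i(a_j)\le q_0$ and $i(b_j)\le q_0$.
\end{lemma}

\begin{proof}
  Let $q$ be a large integer, to be chosen below, and let $\Pi$ be the
  projection onto classes $0,\dots,q$. Denote by $u_j$ and $v_j$ the values of
  $\min(1,\norm{\Pi\xi}^2)$ and $\min(1,\norm{\Pi\eta}^2)$ at the end of round
  $j$. Put $\theta_j=3e_j^2+6\cdot2^{-j}$, so that $\sum\theta_j<\infty$. We
  claim that for $j\ge q+2$
  \begin{equation}\label{e:uv}
    u_j\ge u_{j-1}-\theta_j,\qquad\text{and}\qquad
    v_j\ge v_{j-1}-\theta_j\ \text{ if }a_j\le b_j .
  \end{equation}
  In such a round, steps 1 and 4 do not affect $\Pi\xi$ and $\Pi\eta$, and
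  step 5 does not decrease their norms. Step 2 affects only $\Pi\eta$, and
  step 3 only $\Pi\xi$. Let $\xi,\eta$ now stand for the coordinates between
  steps 2 and 3. By Lemma~\ref{l:test}(a,c),
  \begin{equation}\label{e:paid}
    \sum_{t<a_j}\norm{J_t\xi}^2\le e_j^2,\qquad
    \sum_{t<b_j}\norm{J_t\eta}^2\le e_j^2 .
  \end{equation}

  Step 3 replaces $\Pi\xi$ by $\Pi\xi-\sum_t\Pi J_th_t$. Let $w$ be the part of
  this sum with $t<a_j$. By \eqref{e:paid} we have
  $\abs{\ip{\Pi\xi}{w}}\le e_j^2$, so that
  \[
    \norm{\Pi\xi-w}^2\ge\norm{\Pi\xi}^2-2e_j^2 .
  \]
  By Lemma~\ref{l:balance} there are at most two terms with
  $a_j\le t\le b_j$, each of norm at most $2^{-j}$. The terms with $t>b_j$
  contribute at most $2^{-j}$ in total, by Lemma~\ref{l:test}(c). Since the
  function $s\mapsto\min(1,s^2)$ has Lipschitz constant $2$, the first
  inequality of \eqref{e:uv} follows.

  Before step 2 the vector $\Pi\eta$ was equal to
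  $\Pi\eta+\sum_t\Pi J_tg_t$. Let $w$ now be the part of this sum with
  $t<b_j$. Then $\norm w\le e_j$ by \eqref{e:J}, and
  $\abs{\ip{\Pi\eta}{w}}\le e_j^2$ by \eqref{e:paid}, so that
  \[
    \norm{\Pi\eta+w}^2\le\norm{\Pi\eta}^2+3e_j^2 .
  \]
  The term with $t=b_j$ has norm at most $2^{-j}$. If $a_j\le b_j$, the terms
  with $t>b_j$ contribute at most $2^{-j}$ in total. This completes the proof
  of \eqref{e:uv}.

  We take $q$ so large that $\sum_{j>q}\theta_j\le\kappa^2/8$; in particular,
  $e_j\le\kappa/4$ for $j>q$. There are two cases.

  \emph{Case 1: $a_j\le b_j$ for all large $j$.} We may assume that this holds
  for all $j>q$. At the end of round $q$ every cell lies in one of the classes
  $0,\dots,q$. Round $q+1$ decreases the norm of $\eta$ on these cells by at
  most $e_{q+1}$. Hence $v_{q+1}\ge\kappa^2/4$, and by \eqref{e:uv} we have
  $v_j\ge\kappa^2/8$ for all $j>q$. So, for large $j$, we have
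  $\norm{\Pi\eta}\ge\kappa/\sqrt8-e_j>e_j$ between steps 2 and 3. By
  \eqref{e:J} and \eqref{e:paid} this is impossible if $i(b_j)>q$. Thus
  $i(a_j)\le i(b_j)\le q$.

  \emph{Case 2: $b_j<a_j$ for infinitely many $j$.} Choose $q$ so that this
  holds for $j=q+1$, and consider that round. After step 1 we have
  $\norm\xi\ge\kappa$, and all the cells present at that moment will belong to
  classes $0,\dots,q$. Among them, the sets $G_t$ with $t<a_j$ carry a part of
  $\xi$ of norm at most $e_j$, by Lemma~\ref{l:test}(c) for step 2. On the
  remaining ones, step 3 changes $\xi$ by the vector
  \[
    -\sum_tJ_th_t-\sum_{t\ge a_j}\hP_{G_t}h_t .
  \]
  Since $a_j>b_j$, its norm is at most $\norm h+\varepsilon\le e_j$. Step 4
  does not affect these cells. Hence
  $u_{q+1}\ge(\kappa-2e_{q+1})^2\ge\kappa^2/4$, and by \eqref{e:uv} we have
  $u_j\ge\kappa^2/8$ for all $j>q$. As in Case 1, \eqref{e:J} and
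  \eqref{e:paid} now give $i(a_j)\le q$ for large $j$. By
  Lemma~\ref{l:balance}, $i(b_j)\le q+1$.

  In both cases we can take $q_0=q+1$.
\end{proof}

Fix $i>q_0$ so large that $3e_i<\kappa$, and that \eqref{e:kappa} and the
conclusion of Lemma~\ref{l:bounded} hold in all rounds $j\ge i$. Let $L$ be the
constant of the double test in round $i$, and let $\Omega_0$ be the value of
$\Omega(W_i)$ just after this test. We claim that each later extension, say the
$n$-th, decreases $\Omega(W_i)$ by at most $2^{-n}/L$.

In steps 1 and 4 the weights vanish on $W_i$, and nothing changes. In step 2 of
a round $j>i$ the $t$-th weight vanishes on $W_i$ unless $i(t)=i$, and in that
case $t>a_j$ by Lemma~\ref{l:bounded}. So on $W_i$ the vector $\xi$ is
unchanged, while $\eta$ changes by at most $\varepsilon_n$. Hence $\Omega(W_i)$
changes by at most $\norm{\Phi_{n-1}}\varepsilon_n$. In the same way, step 3
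changes it by at most $\norm{\Phi_{n-1}^{-1}}\varepsilon_n$. Step 5 decreases
it by at most $\varepsilon_n$, by Lemma~\ref{l:refine}(b). The claim now follows
from \eqref{e:eps}.

Thus $\Omega(W_i)\ge\Omega_0-1/L$ in all later frames. On the other hand, by
Lemma~\ref{l:refine}(c) and \eqref{e:r}, the value of $\Omega(W_i)$ just before
step 5 of round $j$ tends to $0$ as $j\to\infty$. Therefore $\Omega_0\le1/L$.
By Lemma~\ref{l:double}(b), just after step 3 of round $i$ one of the numbers
$\norm{\hP_{X_i}\xi}$ and $\norm{\hP_{Y_i}\eta}$ is at most $e_i$. Together with
\eqref{e:fresh} this gives $\kappa\le3e_i$, a contradiction. We have arrived at
the following result.

\begin{proposition}\label{p:main}
  For every admissible sequence $(\sigma_k)$ there are a normal operator $D$,
  whose spectrum and essential spectrum are equal to $\Sigma$, and a compact
  operator $K$ with $s_k(K)\le\sigma_k$ for all $k$, such that $D+K$ has no
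  invariant subspace.
\end{proposition}

\section{Compact perturbations of self-adjoint and normal operators}
\label{s:cons}

In this section the Hilbert space is infinite dimensional.

\begin{theorem}\label{t:sa}
  For a positive non-increasing sequence $(\sigma_k)$ the following are
  equivalent.
  \begin{enumerate}
    \item[(i)] There is an operator $T$ without invariant subspaces such that
      $\Im T$ is compact and $s_k(\Im T)\le\sigma_k$ for all $k$.
    \item[(ii)] $\sum_k\sigma_k/k=\infty$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  That (i) implies (ii) is Macaev's theorem, quoted in the introduction.
  Conversely, apply Proposition~\ref{p:main} to $\Sigma=[-1,1]$ and the
  sequence $(\sigma_{2k})$. Then $D$ is self-adjoint, so $T=D+K$ satisfies
  $\Im T=\Im K$, and $s_k(\Im K)\le s_{\lceil k/2\rceil}(K)\le\sigma_k$.
\end{proof}

For instance, there is an operator without invariant subspaces with
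$s_k(\Im T)\le1/\log(k+1)$, while no higher power of the logarithm is possible.

Recall that $R$ is essentially normal if $R^*R-RR^*$ is compact. We use two
standard facts. By the Brown--Douglas--Fillmore theorem~\cite{BDF}, two
essentially normal operators with the same essential spectrum, and with the same
Fredholm indices outside it, are unitarily equivalent modulo a compact operator.
By the Weyl--von Neumann--Berg theorem \cite[Section~II.4]{D}, two normal
operators having the same spectrum without isolated points are unitarily
equivalent modulo a compact operator of arbitrarily small norm.

\begin{theorem}\label{t:normal}
  An essentially normal operator $R$ has a compact perturbation without
  invariant subspaces if and only if its essential spectrum $\Sigma$ is
  connected and contains more than one point, and $R-\lambda I$ has index zero
  for all $\lambda\notin\Sigma$. If $R$ is normal and its spectrum is connected
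  and contains more than one point, then the perturbation can be chosen of
  arbitrarily small norm.
\end{theorem}

\begin{proof}
  Let $T$ be a compact perturbation of $R$ without invariant subspaces. Neither
  $T$ nor $T^*$ has an eigenvalue, so $T-\lambda I$ is invertible whenever it is
  Fredholm. Thus the indices vanish, and the spectrum of $T$ is $\Sigma$. It is
  connected, since otherwise a Riesz projection would give an invariant
  subspace. If $\Sigma=\{\lambda\}$, then $T-\lambda I$ is compact by essential
  normality, and $T$ has an invariant subspace by~\cite{AS}.

  Conversely, after adding a scalar to $R$ we may assume that $0\in\Gamma$.
  Apply Proposition~\ref{p:main} to $\Sigma$ and a small constant sequence. By
  the two facts above, $D$ is unitarily equivalent to a compact perturbation of
  $R$, and this perturbation can be taken small if $R$ is normal with spectrum
  $\Sigma$.
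\end{proof}

In particular, multiplication by the independent variable on $L_2[0,1]$ and the
bilateral shift on $\ell_2(\mathbb Z)$ both have arbitrarily small compact
perturbations without invariant subspaces.

Finally, let us indicate why there is no conflict with \cite{L3,S,LS}, according
to which the operators of Theorem~\ref{t:sa} do have invariant real-linear
subspaces. Such a subspace only provides vectors with $\Re\ip{p(T)x}{y}=0$ for
real polynomials $p$. This controls the real parts of the numbers
$\ip{\xi_c}{\eta_c}$, whereas \eqref{e:r} controls their moduli. Nor can the
construction be repeated with real matrices, because the children in
Lemma~\ref{l:refine} are the eigenspaces of a cyclic shift.

\end{document}
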